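\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Chi}{\tilde{\chi}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\bbC}{\mathbb C}
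\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\ee}{\mathbf e}

\title{Complete rationality for $\II_1$ factors and modularity of $\Chi(M)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The approximately inner, centrally trivial bimodules of a $\II_1$ factor $M$ form a braided unitary tensor category $\Chi(M)$ extending Connes' $\chi(M)$. We call $M$ completely rational if the flip on $M\otimes M$ factors, up to finite index, into a centrally trivial part and an approximately inner part. For such factors we prove the analog of the Kawahigashi--Longo--M\"uger theorem on conformal nets. The category $\Chi(M)$ is modular, and $M\otimes M^{\op}$ extends the tensor product of a full factor and an amenable factor with index the global dimension of $\Chi(M)$. Conversely, every tensor factor of a finite index extension of this kind is completely rational.

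As a consequence we characterize the factors $N\otimes R$ with $N$ full, a problem going back to Connes. We also use real quadratic fields to construct completely rational $\II_1$ factors that are not themselves finite index extensions of such a tensor product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The braided tensor categories of chiral conformal field theory are governed by a theorem of Kawahigashi, Longo, and M\"uger \cite{KLM}. It isolates a finiteness condition, complete rationality, under which the representations of a conformal net form a modular category, and it expresses the global dimension of this category as a Jones index. In this article we prove such a theorem for a single $\II_1$ factor.

Connes \cite{Con75} attached to a $\II_1$ factor $M$ the abelian group $\chi(M)$ of outer classes of automorphisms that are both approximately inner and centrally trivial. V.~Jones \cite{Jon} found a quadratic form on this group. Popa \cite{Pop94} replaced automorphisms by bifinite bimodules and obtained a tensor category $\Chi(M)$. Chen, C.~Jones, and Penneys \cite{CJP} showed that $\Chi(M)$ is braided and that it transforms under local extensions as the representation category of a net does. They also showed that it is a Drinfeld center for the limit $M_\infty$ of the Jones tower of a finite depth non-Gamma subfactor. The analogy with nets cannot go much further without a hypothesis, since Chen \cite{Che} has realized the symmetric category $\mathsf{Rep}(G)$ as $\Chi(M)$ for every finite group $G$.

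A hypothesis is also missing in an older problem. Let $R$ be the hyperfinite $\II_1$ factor. A factor $N\otimes R$ with $N$ full is called \emph{s-McDuff}. Connes asked whether the vanishing of $\chi$ characterizes these among McDuff factors, and Popa \cite{Pop10} showed that it does not. The same question is posed for $\Chi$ in \cite[\S6]{CJP}, and the answer is again negative (Example \ref{ex:infinite}). The reason is that $\Chi(M)$ measures how much the centrally trivial and the approximately inner bimodules overlap. It does not say whether there are enough of them.

We show that one condition addresses both problems. It concerns the flip $\sigma$ of $M\otimes M$ and its bimodule $[\sigma]$. By Connes' work \cite{Con76}, $\sigma$ is approximately inner exactly when $M\cong R$, and it is centrally trivial exactly when $M$ is full.

\begin{defn*}
A $\II_1$ factor $M$ is \emph{completely rational} if there is a nonzero bifinite centrally trivial $M\otimes M$-bimodule $X$ such that $[\sigma]\boxtimes X$ is approximately inner.
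\end{defn*}

\begin{thmalpha}\label{thm:A}
If $M$ is completely rational, then $\Chi(M)$ is a unitary modular tensor category. Moreover, $\Chi(M\otimes P)\cong\Chi(M)\boxtimes\Chi(P)$ as braided categories for every $\II_1$ factor $P$.
\end{thmalpha}

Our main result determines which factors are completely rational. Call a $\II_1$ factor \emph{elementary} if it has the form $A\otimes B$ with $A$ full and $B$ amenable, where either may be a matrix algebra. So an elementary factor is full, hyperfinite, or s-McDuff. A \emph{dual pair} in a $\II_1$ factor $N$ consists of a full subfactor $A$ and an amenable subfactor $B$, each the relative commutant of the other, such that the \emph{index} $[N:A\otimes B]$ is finite.

\begin{thmalpha}\label{thm:B}
The following are equivalent for a $\II_1$ factor $M$.
\begin{enumerate}
\item $M$ is completely rational.
\item $M\otimes M^{\op}$ contains a dual pair.
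\item For some $\II_1$ factor $P$, the factor $M\otimes P$ has an elementary subfactor of finite index.
\end{enumerate}
In this case, the index of every dual pair in $M\otimes M^{\op}$ is the global dimension of $\Chi(M)$.
\end{thmalpha}

The dual pair takes the place of the two-interval inclusion of \cite{KLM}. Condition (1) mentions no subalgebra of $M$, so the full and amenable factors in (2) have to be built from the bimodule $X$ alone. When $\Chi(M)$ is trivial we obtain an answer to Connes' problem.

\begin{coralpha}\label{cor:C}
The following are equivalent for a $\II_1$ factor $M$.
\begin{enumerate}
\item $M$ is completely rational and $\Chi(M)$ is trivial.
\item The flip of $M\otimes M$ is a product of a centrally trivial automorphism and an approximately inner automorphism.
\item $M\otimes M^{\op}$ is elementary.
\item $M\otimes P$ is elementary for some $\II_1$ factor $P$.
\end{enumerate}
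The factor $M$ is itself elementary if and only if these conditions hold and $M$ is generated by an increasing sequence of subalgebras with spectral gap.
\end{coralpha}

The factors $M_\infty$ of \cite{CJP} have s-McDuff subfactors of finite index, so they are completely rational. Whenever $M$ has an elementary subfactor of finite index, $\Chi(M)$ is a Drinfeld center (Proposition \ref{prop:dualpair}). One might guess that there are no other examples, so that the passage to $M\otimes M^{\op}$ in Theorem \ref{thm:B} is unnecessary. This is false.

\begin{thmalpha}\label{thm:D}
For each prime $p\equiv1\pmod 4$ there is a completely rational McDuff $\II_1$ factor $M$ for which $\Chi(M)$ is pointed with group $\chi(M)\cong\bbZ/p$. The factor $M\otimes M^{\op}$ has an s-McDuff subfactor of index $p$, but $M$ has no elementary subfactor of finite index.
\end{thmalpha}

Along the way we show that the conjugate of an approximately inner bifinite bimodule is approximately inner (Proposition \ref{prop:ai}). This was left open in \cite[\S4]{CJP}.

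Several ideas come from elsewhere. The bimodule $X$ is modeled on the twisted sectors of permutation orbifolds of nets \cite{LX,Mug}. Flips were used to study tensor decompositions of full factors by Isono and Marrakchi \cite{IM}. The random sums in Lemma \ref{lem:random} follow an argument of Ioana and Vaes \cite{IV}. The basic construction serves as a Lagrangian algebra in \cite{CJP}, and also in \cite{HJJY}, which proves a modularity theorem for abstract spin chains. The factors of Theorem \ref{thm:D} are analogs of the stabilizer models of \cite{MECW}, which condense a lattice of bosons in an $\bbR$ gauge theory.

Two things are not done here. We do not know whether the spectral gap assumption in Corollary \ref{cor:C} is needed (Question \ref{q}). We also do not construct the 3-category of von Neumann algebras proposed in \cite{CJP}, although by analogy with \cite{BDH} we expect complete rationality to describe its dualizable objects.

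\subsection*{Outline}
We fix notation and recall $\Chi(M)$ in \S\ref{sec:prelim}. In \S\ref{sec:tensor} we study approximate innerness and central triviality over tensor products. In \S\ref{sec:twists} we introduce twists and prove Theorem \ref{thm:A}. Theorem \ref{thm:B} and Corollary \ref{cor:C} are proved in \S\ref{sec:structure}, and Theorem \ref{thm:D} in \S\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

Apart from ultrapowers, all von Neumann algebras have separable predual. We write $\otimes$ for the spatial tensor product, $\tau$ for tracial states, $E_P$ for trace preserving expectations, and $\omega$ for a free ultrafilter. Our reference for tensor categories is \cite{EGNO}.

\subsection{Central sequences and bimodules}

Let $P\subseteq M$ be tracial von Neumann algebras. A bounded sequence $(x_n)$ in $M$ \emph{asymptotically commutes} with $P$ if $\|[x_n,y]\|_2\to0$ for all $y\in P$. It is \emph{central} if this holds for $P=M$, and it \emph{lies asymptotically} in $P$ if $\|x_n-E_P(x_n)\|_2\to0$. We say $P$ has \emph{spectral gap} in $M$ if every bounded sequence that asymptotically commutes with $P$ lies asymptotically in $P'\cap M$. This is the weak form of spectral gap in \cite{Pop12}.

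A central sequence in a finite factor satisfies $x_n-\tau(x_n)\to0$ weakly. The factor is \emph{full} if every central sequence lies asymptotically in $\bbC$. Otherwise it has central sequences of projections of any prescribed trace \cite{Dix}.

A $\II_1$ subfactor $P\subseteq N$ of finite index has a Pimsner--Popa basis $(m_i)$ with $m_1=1$, with $E_P(m_i)=0$ for $i\geq2$, and with $\sum_im_im_i^*=[N:P]$ \cite{PP}. We only use bases of this kind. For $x\in N$ and $y$ in any $N$-bimodule,
\begin{equation}\label{eq:average}
\Big[x,\sum_im_iym_i^*\Big]=\sum_{i,j}m_j\,[E_P(m_j^*xm_i),y]\,m_i^*.
\end{equation}
So $\sum_im_iym_i^*$ commutes with $N$ if $y$ commutes with $P$, and the same holds asymptotically.

From now on bimodules are Hilbert bimodules. A bimodule is \emph{bifinite} if both of its von Neumann dimensions are finite. We write $XY$ for the Connes fusion of two $M$-bimodules, and $\boxtimes_Q$ for fusion over a subalgebra $Q$. The conjugate of $X$ is $\overline X$, and $X^{\op}$ denotes $X$ viewed as an $M^{\op}$-bimodule. The exterior product $X\otimes X'$ of an $M$-bimodule and a $P$-bimodule is an $M\otimes P$-bimodule. We use leg notation, so that $X_{13}$ is $X$ placed on the first and third tensor factors, with trivial bimodules on the others. For $\theta\in\Aut(M)$, the bimodule $[\theta]$ is $L^2M$ with $x\cdot\xi\cdot y=x\xi\theta(y)$. Thus $[\theta][\theta']\cong[\theta\theta']$.

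For a bounded vector $\xi$ in a bifinite bimodule $X$, let $L_\xi:L^2M\to X$ be the map $x\mapsto\xi x$. A \emph{central sequence of vectors} is a sequence $(\xi_n)$ with $\sup_n\|L_{\xi_n}\|<\infty$ and $\|x\xi_n-\xi_nx\|\to0$ for all $x\in M$. By the Pimsner--Popa inequality, the norm $\|L_\xi\|$ is equivalent to its left handed version, and to its version for any finite index subfactor.

\subsection{The braided category $\Chi(M)$}

A bifinite $M$-bimodule $X$ is \emph{centrally trivial} if $\|x_n\xi-\xi x_n\|\to0$ for all $\xi\in X$ and all central sequences $(x_n)$ in $M$. It suffices to check this for $\xi$ in a generating set, and the condition passes to $\overline X$ and $X^{\op}$. The bimodule $X$ is \emph{approximately inner} if it has an \emph{approximately inner basis}. This means finitely many central sequences of vectors $(b_i^{(n)})_n$ with $\sum_iL_{b_i^{(n)}}L^*_{b_i^{(n)}}\to1$ strongly. We call $X$ \emph{local} if $X$ and $\overline X$ have both properties. The local bimodules are the objects of $\Chi(M)$.

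\begin{facts}
We use the following results from \cite[\S\S3--5]{CJP}.
\begin{enumerate}[label=($\chi$\arabic*)]
\item\label{f:closed} Each of the two classes is closed under finite direct sums, summands, fusion, and transport along invertible bimodules.
\item\label{f:braid} Let $Y$ be approximately inner with basis $(b_i^{(n)})$, and let $K$ be centrally trivial with an ordinary basis $(c_j)$. Then
$$u_{Y,K}=\lim_n\sum_{i,j}|c_j\boxtimes b_i^{(n)}\rangle\langle b_i^{(n)}\boxtimes c_j|$$
is a unitary intertwiner $YK\to KY$, natural in both variables, with
$$u_{YY',K}=(u_{Y,K}\boxtimes1)(1\boxtimes u_{Y',K}),\qquad u_{Y,KK'}=(1\boxtimes u_{Y,K'})(u_{Y,K}\boxtimes1).$$
Its restriction to local bimodules is the braiding of $\Chi(M)$.
\item\label{f:ext} Let $N\subseteq N_1$ be an irreducible finite index subfactor such that $Q={}_NL^2(N_1)_N$ is local. The Q-system $Q$ is commutative if its approximately inner bases consist of central sequences of $N_1$. In that case $\Chi(N_1)$ is the category $\Chi(N)^{\loc}_Q$ of local $Q$-modules.
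\item\label{f:triv} If $M$ is elementary, then $\Chi(M)$ is trivial.
\end{enumerate}
\end{facts}

\section{Approximately inner and centrally trivial bimodules of tensor products}\label{sec:tensor}

This section contains the analytic tools. None of them assumes complete rationality.

\subsection{A criterion for approximate innerness}

The \emph{linking algebra} of a bifinite $M$-bimodule $X$ is the $\II_1$ factor $L=\End((L^2M\oplus X)_M)$. It contains $M$ through the left action. Let $e,f\in M'\cap L$ be the projections onto $L^2M$ and $X$. Under $\xi\mapsto L_\xi$, central sequences of vectors correspond to bounded sequences in $fLe$ that asymptotically commute with $M$.

\begin{prop}\label{prop:ai}
A bifinite $M$-bimodule $X$ is approximately inner if and only if each irreducible summand has a central sequence of vectors that does not tend to $0$. In particular, approximate innerness passes to $\overline X$ and $X^{\op}$. An automorphism $\theta$ is approximately inner if and only if $[\theta]$ is.
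\end{prop}

\begin{proof}
The condition is clearly necessary. For the converse we may assume that $X$ is irreducible, so that $M'\cap eLe=\bbC e$ and $M'\cap fLf=\bbC f$. Let $(v_k)\subseteq fLe$ be the given sequence. After passing to a subsequence, there is $c>0$ with
$$v_k^*v_k\to c\,e/\tau(e),\qquad v_kv_k^*\to c\,f/\tau(f)\qquad\text{weakly.}$$
Let $z=(z_n)$ be in the center of $\cD=M'\cap L^\omega$. If $k_n$ grows fast enough, then $v=(v_{k_n})\in\cD$ satisfies $\tau(zv^*v)=c\,\tau(ze)/\tau(e)$ and $\tau(zvv^*)=c\,\tau(zf)/\tau(f)$. These numbers agree because $z$ is central. As $z$ is arbitrary, the center valued trace of $f$ in $\cD$ is $\tau(f)/\tau(e)$ times that of $e$.

For an integer $m\geq\tau(f)/\tau(e)$ we can therefore write $f=\sum_{i=1}^mb_ib_i^*$ with $b_i\in f\cD e$. By separability, a subsequence of representatives of the $b_i$ is an approximately inner basis.

If $X=[\theta]$ we can take $m=1$. Then $b_1$ is a unitary of $M^\omega$ with $xb_1=b_1\theta(x)$ for $x\in M$, so $\theta$ is approximately inner. Conversely, unitaries approximating $\theta$ give an approximately inner basis of $[\theta]$.
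\end{proof}

\subsection{Central sequences in tensor products}

\begin{lem}\label{lem:random}
Let $M\subseteq L$ and $P$ be tracial von Neumann algebras, and let $T$ be a bounded operator from $L^2L$ to a Hilbert space. Suppose $\|Ty_n\|\to0$ for every bounded sequence $(y_n)$ in $L$ that asymptotically commutes with $M$. Then $\|(T\otimes1)x_n\|\to0$ for every bounded sequence $(x_n)$ in $L\otimes P$ that asymptotically commutes with $M\otimes1$.
\end{lem}

\begin{proof}
Suppose not. We may assume $\|T\|\leq1$, $\|x_n\|\leq1$, and $\|(T\otimes1)x_n\|^2\geq\varepsilon>0$. By Kaplansky density we may take $x_n=\sum_ix_{n,i}\otimes e_{n,i}$ to be a finite sum with $e_{n,i}\in P$ orthonormal. Applying $\id\otimes\tau$ to $x_n^*x_n$ and $x_nx_n^*$ gives $\sum_ix_{n,i}^*x_{n,i}\leq1$ and $\sum_ix_{n,i}x_{n,i}^*\leq1$.

Put $y_n=\sum_iz_ix_{n,i}$, where the $z_i$ are independent and uniform on the unit circle. Then $\bbE\|Sy_n\|^2=\|(S\otimes1)x_n\|^2$ for every bounded operator $S$, and
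$$\bbE\|y_n\|_4^4\leq\tau\Big(\big(\sum_ix_{n,i}^*x_{n,i}\big)^2\Big)+\tau\Big(\big(\sum_ix_{n,i}x_{n,i}^*\big)^2\Big)\leq2.$$
Let $(w_k)$ be a dense sequence of unitaries of $M$, and put $\Delta(y)=\sum_k2^{-k}\|[y,w_k]\|_2^2$. There are positive numbers $\delta_n\to0$ with $\bbE\Delta(y_n)\leq\delta_n$. Comparing expectations, we can fix a value of $y_n$ for which
$$\|Ty_n\|^2\geq\frac\varepsilon4\Big(1+\|y_n\|_4^4+\frac{\Delta(y_n)}{\delta_n}\Big).$$
The left side is at most $\|y_n\|_4^2$. Hence $\|y_n\|_4^2\leq4/\varepsilon$ and $\Delta(y_n)\to0$.

Let $y_n'$ be the point $\|\cdot\|_2$-closest to $y_n$ in the operator norm ball of radius $K$. The nearest point map is a contraction and commutes with unitary conjugation, so $\Delta(y_n')\leq\Delta(y_n)$. Truncating $|y_n|$ at $K$ shows that $\|y_n-y_n'\|_2\leq\|y_n\|_4^2/K$. For large $K$, the numbers $\|Ty_n'\|$ are therefore bounded away from $0$. This contradicts the hypothesis.
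\end{proof}

For automorphisms, the next result is due to Connes \cite{Con76}.

\begin{prop}\label{prop:product}
Let $X$ and $X'$ be nonzero bifinite bimodules over $M$ and $P$. Then $X\otimes X'$ is centrally trivial if and only if $X$ and $X'$ both are. The same holds for approximate innerness.
\end{prop}

\begin{proof}
Let $X$ be centrally trivial. Apply Lemma \ref{lem:random} with $L=M$ and $Tx=x\xi-\xi x$, where $\xi\in X$ is bounded. It shows that $X\otimes L^2P$ is centrally trivial. If $X'$ is also centrally trivial, then so is $X\otimes X'=(X\otimes L^2P)(L^2M\otimes X')$. The converse is clear.

Tensor products of approximately inner bases are approximately inner bases. Conversely, let $X\otimes X'$ be approximately inner. We may assume that $X$ is irreducible. Central sequences of vectors in $X\otimes X'$ lie in $fLe\otimes L'$, where $L$ and $L'$ are the linking algebras. If $X$ were not approximately inner, then $Ty=fye$ would satisfy the hypothesis of Lemma \ref{lem:random} by Proposition \ref{prop:ai}. All these sequences would then tend to $0$, a contradiction.
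\end{proof}

\begin{lem}\label{lem:gap}
Let $A\otimes B\subseteq N$ be a finite index inclusion of $\II_1$ factors with $A$ full. Then $A$ has spectral gap in $N$.
\end{lem}

\begin{proof}
For $N=A\otimes B$, this is Lemma \ref{lem:random} with $Tx=x-\tau(x)$. In particular, tensor products of full factors are full.

Suppose the general statement fails. Then some sequence $(v_n)$ of contractions asymptotically commutes with $A$, is orthogonal to $A'\cap N$, and has $\|v_n\|_2\geq\delta>0$. If $(b_n)$ is bounded in $B$, every weak limit point of $(v_nb_n)$ lies in $A'\cap N$ and is orthogonal to it. So $v_nb_n\to0$ weakly. Taking $b_n=E_B(y^*v_n)^*$ gives $\|E_B(y^*v_n)\|_2\to0$ for each $y\in N$.

Successively faster subsequences of $(v_n)$ thus define $v^{(1)},v^{(2)},\ldots\in A'\cap N^\omega$ with $E_{B^\omega}(v^{(i)*}v^{(j)})=0$ for $i\neq j$. By the first paragraph, the expectation onto $(A\otimes B)^\omega$ maps $A'\cap N^\omega$ into $B^\omega$. So the $v^{(j)}$ generate orthogonal right $(A\otimes B)^\omega$-modules, each of dimension at least $\delta^2$. This is impossible, since $[N^\omega:(A\otimes B)^\omega]<\infty$.
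\end{proof}

\subsection{Recognizing exterior products}

\begin{lem}\label{lem:split}
Let $Q,Q'$ be $\II_1$ factors and $W$ an irreducible bifinite $Q\otimes Q'$-bimodule. Suppose that $W\boxtimes_Q\overline W$ and $\overline W\boxtimes_QW$ each contain a nonzero bifinite $Q$-subbimodule. Then $W\cong X\otimes X'$ for bifinite bimodules $X$ over $Q$ and $X'$ over $Q'$.
\end{lem}

\begin{proof}
Let $Y\subseteq W\boxtimes_Q\overline W$ be nonzero and bifinite, and put $V=\overline W\boxtimes_Q\overline Y$. Then $W\boxtimes_QV$ has a nonzero $Q$-central vector. Such a vector is a closed $Q$-bimodular operator $T:\overline V\to W$ that is square integrable for the canonical trace on the commutant of the right $Q$-action. A spectral projection of $TT^*$ gives a nonzero $Q$-subbimodule of $W$ of finite right dimension. The other hypothesis gives one of finite left dimension.

The two $Q$-actions on $W$ generate a factor, since the center of the algebra they generate commutes with both actions of $Q\otimes Q'$. So $\End_{Q-Q}(W)$ is a factor, and one of our two subbimodules embeds in the other. That one is bifinite, so it has a finite dimensional endomorphism algebra. Hence $\End_{Q-Q}(W)$ is of type $\rm I$, and $W=X\otimes X'$ with $X$ irreducible and bifinite. Both actions of $Q'$ are on the multiplicity space $X'$, which is bifinite because dimensions multiply.
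\end{proof}

\section{Twists and modularity}\label{sec:twists}

In this section we prove Theorem \ref{thm:A} and show that complete rationality passes to tensor factors.

\subsection{Twists}

\begin{defn}
Let $\theta\in\Aut(M)$. A \emph{$\theta$-twist} is a nonzero bifinite centrally trivial $M$-bimodule $X$ such that $[\theta^{-1}]X$ is approximately inner. A \emph{flip twist for $M$} is a $\sigma$-twist over $M\otimes M$.
\end{defn}

Thus $M$ is completely rational if and only if it has a flip twist. By \ref{f:closed} we could use $X[\theta^{-1}]$ in the definition. Hence $X^{\op}$ is a twist over $M^{\op}$, by Proposition \ref{prop:ai}.

\begin{lem}\label{lem:twist}
Let $X$ be a $\theta$-twist.
\begin{enumerate}
\item The $\id$-twists are the nonzero local bimodules. Nonzero summands of $X$ are $\theta$-twists, and $\overline X$ is a $\theta^{-1}$-twist. If $X'$ is a $\theta'$-twist, then $XX'$ is a $\theta\theta'$-twist. The automorphisms that have twists form a normal subgroup.
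\item Every $\theta$-twist is a summand of $ZX$ for some local $Z$.
\item If $Z$ is local, then $ZX\cong XZ\cong[\theta]Z[\theta^{-1}]X$.
\item An exterior product $Y\otimes Y'$ is a $\rho\otimes\rho'$-twist if and only if $Y$ is a $\rho$-twist and $Y'$ is a $\rho'$-twist.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \ref{f:closed} and Proposition \ref{prop:ai}. For (2), a $\theta$-twist $X'$ is a summand of $(X'\overline X)X$. For (3), use the unitaries $u_{Z,X}$ and $u_{[\theta^{-1}]X,Z}$ of \ref{f:braid}. Part (4) is Proposition \ref{prop:product}.
\end{proof}

\begin{ex}\label{ex:elementary}
Let $M=A\otimes B$ be elementary, with partial flips $\sigma_A$ and $\sigma_B$ on $M\otimes M$. Then $\sigma_A$ is centrally trivial by Lemma \ref{lem:gap}, and $\sigma_B$ is approximately inner. So $[\sigma_A]$ is a flip twist.
\end{ex}

\subsection{Proof of Theorem \ref{thm:A}}

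Fix a flip twist $X$ for $M$.

\medskip\noindent\underline{Step 1: tensor products.}
By Proposition \ref{prop:product}, the exterior product defines a tensor functor $\Chi(M)\boxtimes\Chi(P)\to\Chi(M\otimes P)$. It is fully faithful, and it is braided by the formula in \ref{f:braid}. We must show that every irreducible $Z\in\Chi(M\otimes P)$ is in its image.

Over $M\otimes M\otimes P$, Lemma \ref{lem:twist}(3) gives
\begin{equation}\label{eq:slide}
X_{12}Z_{13}\cong Z_{23}X_{12}\cong X_{12}Z_{23}.
\end{equation}
By Frobenius reciprocity, $Z_{13}\overline Z_{23}$ and $\overline X_{12}X_{12}$ have a common summand. As a $P$-bimodule, the first is $Z\boxtimes_P\overline Z$ and the second is a multiple of $L^2P$. So $Z\boxtimes_P\overline Z$ contains $L^2P$. The same argument applies to $\overline Z$. By Lemma \ref{lem:split}, $Z$ is an exterior product, and both factors are local by Proposition \ref{prop:product}.

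\medskip\noindent\underline{Step 2: finiteness.}
Let $a\in\Chi(M)$ be simple. As in \eqref{eq:slide} we have $Xa_1\cong Xa_2$. The irreducible bimodule $a_1\overline a_2=a\otimes\overline a$ therefore satisfies
\begin{equation}\label{eq:finite}
a\otimes\overline a\subseteq\overline XX.
\end{equation}
Since $\overline XX$ is bifinite, $\Chi(M)$ has finitely many simple objects.

\medskip\noindent\underline{Step 3: non-degeneracy.}
Let $a$ be a simple object whose double braiding with every object of $\Chi(M)$ is trivial. We must show that $a\cong L^2M$. By Step 1, $b=a\otimes L^2M$ has trivial double braiding with every object of $\Chi(M\otimes M)$. Put $S=[\sigma]$. For each flip twist $Y$, define a unitary
$$\phi_Y=u_{SY,b}\circ(1_S\boxtimes u_{b,Y}):SbY\longrightarrow SYb\longrightarrow bSY.$$
It is natural in $Y$. If $Z\neq0$ is local, the two identities in \ref{f:braid} give
$$\phi_{XZ}=(u_{SX,b}\boxtimes1_Z)(1_{SX}\boxtimes u_{Z,b}u_{b,Z})(1_S\boxtimes u_{b,X}\boxtimes1_Z)=\phi_X\boxtimes1_Z.$$

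Take $Z=\overline XX$, and let $q\in\End(X\overline X)$ be the projection onto a copy of the trivial bimodule. Naturality for $q\boxtimes1_X\in\End(XZ)$ says that $\phi_X\boxtimes1_{\overline X}\boxtimes1_X$ intertwines $1_{Sb}\boxtimes q\boxtimes1_X$ and $1_{bS}\boxtimes q\boxtimes1_X$. Fusion with $X$ is faithful, so we may cancel the last $1_X$. Thus $\phi_X\boxtimes1_{\overline X}$ restricts to a unitary $Sb\to bS$. This means that $a\otimes L^2M\cong L^2M\otimes a$, and so $a\cong L^2M$.\qed

\subsection{Tensor factors}

\begin{prop}\label{prop:factor}
If $N=M\otimes P$ is completely rational, then so is $M$.
\end{prop}

\begin{proof}
We first show that every irreducible $Z\in\Chi(N)$ is an exterior product. Conjugate $Z\otimes L^2N$ by the automorphism of $N\otimes N$ that exchanges the two copies of $M$. By Theorem \ref{thm:A}, the result has the form $Z'\otimes Z''$. It is a multiple of the trivial bimodule over the first copy of $M$, so $Z'\cong L^2M\otimes b$ with $b$ irreducible. Restricting to the first copy of $P$, we see that $Z$ is a multiple of $b$ as a $P$-bimodule. Hence $Z\cong a\otimes b$.

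By Theorem \ref{thm:A} again, every irreducible local bimodule over $N^{\otimes k}$ is an exterior product of $2k$ bimodules. Tensoring with trivial bimodules gives the corresponding statement over $M^{\otimes j}\otimes P^{\otimes k}$.

The group $S_4\times S_4$ acts on $N^{\otimes4}$ by permuting the copies of $M$ and of $P$. The diagonal elements have twists, hence so does their normal closure, which contains $A_4\times1$. Let $W$ be an irreducible twist for $((12)(34),1)$. Write this automorphism as $\sigma\otimes\theta$ on $Q\otimes Q'$, where $Q=M^{\otimes2}$ and $Q'=M^{\otimes2}\otimes P^{\otimes4}$.

Over $Q\otimes Q'\otimes Q'$, both $W_{12}\overline W_{13}$ and $\overline W_{12}W_{13}$ are twists for $\id\otimes\theta\otimes\theta$. This automorphism also has a twist of the form $L^2Q\otimes V$, obtained by placing $W$ on a copy of $N^{\otimes4}$ inside $Q'\otimes Q'$. By Lemma \ref{lem:twist}(2) and the previous paragraph, all its twists are direct sums of bifinite $Q$-bimodules. So Lemma \ref{lem:split} applies, and $W\cong X\otimes X'$. By Lemma \ref{lem:twist}(4), $X$ is a flip twist for $M$.
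\end{proof}

\section{The structure of completely rational factors}\label{sec:structure}

\subsection{Dual pairs}

\begin{prop}\label{prop:dualpair}
Let $N$ be a $\II_1$ factor with an elementary subfactor of finite index. Then $N$ is completely rational and contains a dual pair. The category $\Chi(N)$ is the Drinfeld center of a fusion category, and $\dim\Chi(N)=[N:A\otimes B]^2$ for every dual pair $(A,B)$.
\end{prop}

\begin{proof}
Cutting by a minimal projection in the relative commutant and amplifying, we find an irreducible elementary subfactor $A_0\otimes B_0\subseteq N$ of finite index. Put $A=B_0'\cap N$ and $B=A'\cap N$. These algebras are each other's relative commutants, and they are factors by irreducibility. The expectation onto $A_0\otimes B_0$ maps $A$ to $A_0$ and $B$ to $B_0$. Hence $A_0\subseteq A$ and $B_0\subseteq B$ satisfy a Pimsner--Popa inequality. So $A$ is full \cite[Prop.~1.11]{PP} and $B$ is amenable.

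Now let $(A,B)$ be any dual pair, and put $P=A\otimes B$. If $A$ or $B$ is a matrix algebra then $N=P$, and we are done by \ref{f:triv} and Example \ref{ex:elementary}. Assume not. For a bifinite $P$-bimodule $V$, put
$$\Ind V=L^2N\boxtimes_PV\boxtimes_PL^2N.$$

\medskip\noindent\underline{Step 1: induction preserves central triviality.}
By Lemma \ref{lem:gap}, central sequences of $N$ lie asymptotically in $B$. If $V$ is centrally trivial, they therefore asymptotically commute with the vectors $1\boxtimes v\boxtimes1$. These vectors generate $\Ind V$.

\medskip\noindent\underline{Step 2: induction preserves approximate innerness.}
Let $V$ be approximately inner, and let $W\subseteq\Ind V$ be irreducible. As a $P$-bimodule, $W$ contains a nonzero summand of $V$. So it contains a sequence $(\xi_n)$ of unit vectors that is central for $P$.

Let $F_n\subseteq B$ be increasing matrix subfactors with dense union, and put $B_n=F_n'\cap B$. Then $B_n'\cap N=A\otimes F_n$. Let $(m_i)$ be a basis of $N$ over $P$. For $i\geq2$ we have $E_{A\otimes F_n}(m_i)=0$. Hence $0$ lies in the $\|\cdot\|_2$-closed convex hull of the tuples $(u^*m_iu)_{i\geq2}$ with $u\in U(B_n)$. So we can choose $u_n\in U(B_n)$ with
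$$\operatorname{Re}\sum_{i\geq2}\langle u_n^*m_iu_n\xi_nm_i^*,\xi_n\rangle\geq-\tfrac12.$$
Then $\eta_n=\sum_im_iu_n\xi_nm_i^*$ satisfies $\operatorname{Re}\langle\eta_n,u_n\xi_n\rangle\geq\frac12$. The sequence $(u_n\xi_n)$ is central for $P$, so $(\eta_n)$ is central for $N$ by \eqref{eq:average}. Proposition \ref{prop:ai} now applies.

\medskip\noindent\underline{Step 3: conclusion.}
Apply Steps 1 and 2 to the dual pair $(A\otimes A,B\otimes B)$ in $N\otimes N$. Since $[\sigma]\Ind V\cong\Ind([\sigma]V)$, the flip twist of Example \ref{ex:elementary} induces a flip twist for $N$. So $\Chi(N)$ is modular by Theorem \ref{thm:A}.

Let $N_1=\langle N,e_P\rangle$ be the basic construction. It is an amplification of $P$. The connected Q-system $Q=L^2N_1=\Ind L^2P$ is local by Steps 1 and 2, and its dimension is $[N:P]$.

If $y\in A'\cap N_1$, then $y\hat1\in L^2N$ is $A$-central, so it lies in $L^2B$. Thus $y$ preserves $L^2P$. The same holds for $y^*$, so $y$ commutes with $e_P$. By Lemma \ref{lem:gap}, any bounded sequence in $N_1$ that asymptotically commutes with $N$ is therefore central in $N_1$. By \ref{f:ext} and \ref{f:triv}, $Q$ is commutative and $\Chi(N)_Q^{\loc}$ is trivial. For a connected commutative Q-system in a modular category, this means that $\dim\Chi(N)=\dim(Q)^2$, and that $\Chi(N)$ is the center of its category of $Q$-modules \cite[\S\S3--4]{DMNO}.
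\end{proof}

\subsection{A dual pair in $M\otimes M^{\op}$}

The first lemma lets us recognize full and amenable subfactors from a flip twist.

\begin{lem}\label{lem:recognize}
Let $T$ be a flip twist for a $\II_1$ factor $N$, and let $A,B\subseteq N$ be subfactors.
\begin{enumerate}
\item If $0\neq\eta\in T$ and $(b\otimes1)\eta=\eta(b\otimes1)$ for all $b\in B$, then $B$ is amenable.
\item Suppose $A$ and $B$ commute and $A\otimes B\subseteq N$ has finite index. If $0\neq\xi\in T$ and $(1\otimes a)\xi=\xi(a\otimes1)$ for all $a\in A$, then $A$ is full.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Viewed in $[\sigma]T$, the vector $\eta$ satisfies $(1\otimes b)\eta=\eta(b\otimes1)$. Let $(v_i^{(n)})_{i\leq m}$ be an approximately inner basis of $[\sigma]T$, and put $\zeta_n=(L^*_{v_i^{(n)}}\eta)_i\in L^2(N\otimes N)^m$. Then $\|\zeta_n\|\to\|\eta\|$ and $\|(1\otimes b)\zeta_n-\zeta_n(b\otimes1)\|\to0$ for $b\in B$. So a multiple of the coarse $B$-bimodule has almost central unit vectors. Hence $B$ is amenable \cite[Thm.~5.1]{Con76}.

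(2) Let $d$ be the index and $(m_i)$ a basis. If $A$ is not full, it has a central sequence of projections $(p_n)$ of trace $t$ with $0<t<d^{-2}$. By \eqref{eq:average}, $x_n=\sum_im_ip_nm_i^*$ is a central sequence of $N$. We have $x_n\geq p_n$ and $\tau(x_n)\to dt$. Normalize $\|\xi\|=1$. Since $T$ is centrally trivial,
\begin{align*}
t=\lim_n\langle(1\otimes p_n)\xi(p_n\otimes1),\xi\rangle&\leq\lim_n\langle(1\otimes x_n)\xi(x_n\otimes1),\xi\rangle\\
&=\lim_n\langle(x_n\otimes x_n)\xi,\xi\rangle=d^2t^2.
\end{align*}
This contradicts the choice of $t$.
\end{proof}

Now let $M$ be completely rational. The group $S_n$ acts on $M^{\otimes n}$, with $g$ moving the $i$-th leg to the $g(i)$-th. Permutations are composed from right to left. Every permutation has a twist by Lemma \ref{lem:twist}. On an $M^{\otimes n}$-bimodule, we write $\ell_i$ and $r_i$ for the left and right actions of the $i$-th leg, and also for their ranges. For $J\subseteq\{1,\dots,n\}$, let $S_J\subseteq S_n$ be the group of permutations of $J$.

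\begin{lem}\label{lem:reconnect}
Let $W$ be a $g$-twist and $W'$ a $g'$-twist over $M^{\otimes n}$. Suppose $g'\in S_J\,g\,S_{J'}$, and $J$ meets every orbit of $g'$. Then $W'$ embeds in a multiple of $W$ by an isometry that intertwines $\ell_i$ for $i\notin J$ and $r_i$ for $i\notin J'$.
\end{lem}

\begin{proof}
Write $g'=kgk'$. Choose twists $U$ for $k$ and $U'$ for $k'$ that are trivial outside the legs in $J$ and $J'$ respectively. Then $UWU'$ is a $g'$-twist, so $W'\subseteq ZUWU'$ with $Z$ local.

By Theorem \ref{thm:A}, $Z$ is a direct sum of products of bimodules $a_i$, where $a\in\Chi(M)$. By Lemma \ref{lem:twist}(3), $a_iY\cong a_{g'(i)}Y$ for every $g'$-twist $Y$. So each such factor can be moved to a leg in $J$. Thus $W'\subseteq VWU'$, where $V$ is a bifinite bimodule over $M^{\otimes J}$, extended trivially.

Embed $V$ in a multiple of $L^2(M^{\otimes J})$ as a right module, and $U'$ in a multiple of $L^2(M^{\otimes J'})$ as a left module. This gives the required embedding.
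\end{proof}

\begin{thm}\label{thm:double}
If $M$ is completely rational, then $\cM=M\otimes M^{\op}$ has an elementary subfactor of finite index.
\end{thm}

\begin{proof}
Let $X$ be a flip twist, and let $Z$ be an irreducible summand of the $M^{\otimes3}$-bimodule $X_{12}X_{13}$. It is a twist for $g=(12)(13)$, which sends $1\mapsto3\mapsto2\mapsto1$. We divide the six actions on $Z$ into three pairs:
$$\ell_3\vee r_2,\qquad A_0=\ell_1\vee r_1,\qquad B_0=\ell_2\vee r_3.$$
These three algebras commute with each other and generate $B(Z)$. So each of them is a factor, and so is $A_0\vee B_0$. (For orientation, if $M=N\otimes R$ then $A_0$ is an amplification of $N\otimes N^{\op}$, and $B_0$ is an amplification of $R\otimes R^{\op}$.)

\medskip\noindent\underline{Step 1: $\ell_3\vee r_2\cong\cM$, and it has finite index in $(A_0\vee B_0)'$.}
Write the first copy of $X$ as a summand of $L^2(M\otimes M)^k$ as a right module. Do the same for the second copy as a left module. Then
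$$X_{12}X_{13}=p_1p_2\big(\bbC^k\otimes L^2M\otimes L^2M\otimes L^2M\otimes\bbC^k\big).$$
Here $p_1$ is a projection in the factor $\tilde P_1$ generated by the first $M_k(\bbC)$ and left multiplication on legs $1,2$. Similarly, $p_2$ is a projection in the factor $\tilde P_2$ generated by the second $M_k(\bbC)$ and right multiplication on legs $1,3$.

The actions $\ell_3$ and $r_2$ are the standard ones. They give a normal action of $\cM$, whose commutant on the ambient space is $\tilde P_1\vee\tilde P_2$. So its commutant on $X_{12}X_{13}$ is generated by the commuting $\II_1$ factors $P_j=p_j\tilde P_jp_j$.

Since $X$ is bifinite, $\ell_1\vee\ell_2\subseteq P_1$ and $r_1\vee r_3\subseteq P_2$ have finite index. Let $(m_i)$ and $(n_j)$ be bases, and let $c$ be the inverse of the product of the two indices. By \eqref{eq:average},
$$E(y)=c\sum_{i,j}m_in_j\,y\,n_j^*m_i^*$$
is a normal conditional expectation from $(\ell_1\vee\ell_2\vee r_1\vee r_3)'$ onto $\cM$. It satisfies $E(y)\geq cy$ for $y\geq0$. The projection onto $Z$ lies in the relative commutant of this inclusion. Cutting by it, we see that $(A_0\vee B_0)'$ is a $\II_1$ factor containing $\cM$ with finite index \cite[\S1.1]{Pop95}.

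\medskip\noindent\underline{Step 2: $A_0\vee B_0\cong A_0\otimes B_0$.}
In $S_4$ we have $g=(34)\cdot(14)(23)\cdot(24)$. Apply Lemma \ref{lem:reconnect} with $J=\{3,4\}$ and $J'=\{2,4\}$. It embeds $Z\otimes L^2M$ in a multiple of $X_{14}X_{23}=X\otimes X$, intertwining $\ell_1,r_1,\ell_2,r_3$. On $X\otimes X$, the actions $\ell_1,r_1$ are on the first factor and $\ell_2,r_3$ are on the second. The claim follows.

\medskip\noindent\underline{Step 3: two intertwiners.}
The bimodule $T=X\otimes X^{\op}$ is a flip twist for $\cM$. Let $T\boxtimes_{\cM}Z$ be the fusion over the right action of $\cM\otimes1$. It can be written as the $M^{\otimes5}$-bimodule
$$W=X_{34}Z_{123}X_{25}.$$
In this description, the left actions of $\cM\otimes1$ and $1\otimes\cM$ on $T$ become $\ell_3\otimes r_2$ and $\ell_4\otimes r_5$. The actions $\ell_1,r_1,\ell_2,r_3$ are still those of $Z$. The bimodule $W$ is a twist for $h=(34)g(25)$, which sends $1\mapsto4\mapsto3\mapsto2\mapsto5\mapsto1$.

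First, $g=(15)h(14)$. Apply Lemma \ref{lem:reconnect} to $W'=Z_{123}$ with $J=J'=\{1,4,5\}$. The resulting embedding intertwines $\ell_2,\ell_3,r_2,r_3$. So there is a nonzero map
$$\Psi:Z\to T\boxtimes_{\cM}Z$$
that commutes with $B_0$ and intertwines $\cM$ with $\cM\otimes1$.

Second, let $W'=Z_{154}$. This is a twist for the cycle $1\mapsto4\mapsto5\mapsto1$, which equals $\gamma h$ for the cycle $\gamma:2\mapsto3\mapsto5\mapsto2$. Apply Lemma \ref{lem:reconnect} with $J=\{2,3,5\}$ and $J'=\emptyset$. The embedding intertwines $\ell_1,r_1,\ell_4,r_5$, and on $Z_{154}$ the algebra $\cM$ acts by $\ell_4\otimes r_5$. So there is a nonzero map
$$\Phi:Z\to T\boxtimes_{\cM}Z$$
that commutes with $A_0$ and intertwines $\cM$ with $1\otimes\cM$.

\medskip\noindent\underline{Step 4: conclusion.}
By Steps 1 and 2, $A_0\otimes B_0$ is of type $\II$. So $A_0$ and $B_0$ are semifinite, and at least one of them is of type $\II$. We can therefore choose finite projections $p\in A_0$ and $q\in B_0$ such that $\dim_{\cM}(pqZ)=1/m$ for an integer $m$. Identify $pqZ\otimes\bbC^m$ with $L^2\cM$ as a left $\cM$-module. Then
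$$A=(pA_0p)^{\op},\qquad B=(qB_0q\otimes M_m(\bbC))^{\op}$$
become commuting subfactors of $\cM$, acting on the right. By Step 1, $A\otimes B\subseteq\cM$ has finite index.

Since $B_0$ is a factor, $qb\Phi b'q\neq0$ for some $b,b'\in B_0$. This map commutes with the factor $A_0$, so it remains nonzero after cutting by $p$. Tensoring with $\bbC^m$ gives a nonzero map $L^2\cM\to T\boxtimes_{\cM}L^2\cM=T$. It sends $\hat1$ to a nonzero vector $\xi$ with $(1\otimes a)\xi=\xi(a\otimes1)$ for $a\in A$.

In the same way, $\Psi$ gives a nonzero $\eta\in T$ with $(b\otimes1)\eta=\eta(b\otimes1)$ for $b\in B$. By Lemma \ref{lem:recognize}, $A$ is full and $B$ is amenable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Theorem \ref{thm:double} and Proposition \ref{prop:dualpair} give (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is trivial. Propositions \ref{prop:dualpair} and \ref{prop:factor} give (3)$\Rightarrow$(1).

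The map $X\mapsto X^{\op}$ is a dimension preserving bijection between the local bimodules of $M$ and those of $M^{\op}$. So $\dim\Chi(M\otimes M^{\op})=(\dim\Chi(M))^2$ by Theorem \ref{thm:A}. The index formula now follows from Proposition \ref{prop:dualpair}.
\end{proof}

\subsection{Connes' problem}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Assume (1), and let $X$ be an irreducible flip twist. Since $\Chi(M\otimes M)$ is trivial, $X\overline X$ and $\overline XX$ are multiples of the trivial bimodule. So $X$ is invertible. The local bimodule $XX$ is then trivial, so $X$ has von Neumann dimension $1$. Hence $X=[\alpha]$ for a centrally trivial automorphism $\alpha$, and $\sigma\alpha$ is approximately inner by Proposition \ref{prop:ai}. This gives (2).

If (2) holds, there is an invertible flip twist, and \eqref{eq:finite} gives (1). The implication (1)$\Rightarrow$(3) is the index formula of Theorem \ref{thm:B}, and (3)$\Rightarrow$(4) is trivial. Finally, (4)$\Rightarrow$(1) follows from Theorems \ref{thm:A} and \ref{thm:B} and \ref{f:triv}.

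An elementary factor $A\otimes B$ is generated by the subalgebras $A\otimes F_n$, for increasing matrix algebras $F_n\subseteq B$. These have spectral gap by Lemma \ref{lem:gap}.

Conversely, assume (1)--(4), and let $M$ be generated by increasing subalgebras $M_n$ with spectral gap. Write $\cM=M\otimes M^{\op}=A\otimes B$ with $A$ full and $B$ amenable. For $C\subseteq M$ put $\tilde C=C\otimes C^{\op}$. Write $C\subset_\varepsilon C'$ if $\|x-E_{C'}(x)\|_2\leq\varepsilon$ on the unit ball of $C$. Fix $\varepsilon=1/10$.

Put $Q_n=M_n'\cap M$. Bounded sequences $x_n\in\tilde Q_n$ are central in $\cM$, so they lie asymptotically in $B$. Hence we can fix $Q=Q_n$ with $\tilde Q\subset_\varepsilon B$. Put $P=Q'\cap M$ and $D=P\vee Q$, so that $D'\cap M=Z(D)=Z(Q)$. Averaging over $U(\tilde Q)$ shows that $A\subset_{2\varepsilon}\tilde P$.

Apply Lemma \ref{lem:random} to each leg with $T=1-E_Q$. It shows that central sequences of $\cM$ lie asymptotically in $\tilde Q$. So there is a matrix subfactor $F\subseteq B$ such that $B_1=F'\cap B$ satisfies $B_1\subset_\varepsilon\tilde Q$.

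We now use Popa's convexity argument twice. It rests on the identity $\|ue_Cu^*-e_C\|_2=\sqrt2\,\|u-E_C(u)\|_2$ in $L^2\langle\cM,e_C\rangle$, for unitaries $u$.

First, $L^2\langle\cM,e_B\rangle$ has a $Q$-central vector within $\sqrt2\,\varepsilon$ of $e_B$. This bimodule is weakly contained in the coarse one. So the vector is supported under the largest projection $z_0\in Z(Q)$ for which $Qz_0$ is amenable. Hence $\tau(1-z_0)\leq2\varepsilon^2$.

Second, $L^2\langle\cM,e_{\tilde D}\rangle$ has an $A\otimes B_1$-central vector within $3\sqrt2\,\varepsilon$ of $e_{\tilde D}$. Let $H$ be the summand of $L^2\langle M,e_D\rangle$ cut out by the central projection $Jz_0J$. The component of $e_{\tilde D}$ in $H\otimes H^{\op}$ has norm $\tau(z_0)>3\sqrt2\,\varepsilon$. So $H\otimes H^{\op}$ has a nonzero $A\otimes B_1$-central vector. These vectors form a bimodule over the matrix algebra $F$, so one of them is $\cM$-central and nonzero. Therefore $H$ has a nonzero $M$-central vector.

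Since $M'\cap\langle M,e_D\rangle=JZ(D)J$, there is a nonzero projection $z\leq z_0$ in $Z(D)$ with $\dim(L^2(M)z)_D<\infty$. For any nonzero projection $z'\in Z(D)$, the module $L^2(M)z'$ contains $\lfloor1/\tau(z')\rfloor$ copies of $L^2(Dz')$, so its dimension is at least $\frac12$. We may thus take $z$ minimal. Then $Pz\otimes Qz\subseteq zMz$ is a subfactor of finite index $d$, and $Qz$ is amenable.

We claim that $Pz$ is full. Otherwise let $(p_n)$ be a central sequence of projections in $Pz$ of normalized trace $t$, where $0<t<1/d$. As in Lemma \ref{lem:recognize}, $x_n=\sum_im_ip_nm_i^*\geq p_n$ is central in $zMz$. It is asymptotically the compression of a central sequence of $M$, so it lies asymptotically in $Qz$. Then $t\leq\lim\tau(p_nx_n)=dt^2$, a contradiction.

So $M$ has an elementary subfactor of finite index. By Proposition \ref{prop:dualpair}, it has a dual pair of index $1$.
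\end{proof}

\begin{ex}\label{ex:infinite}
Complete rationality cannot be dropped from Corollary \ref{cor:C}. Consider an infinite tensor product $M=\bigotimes_{n\geq1}N_n$ of full $\II_1$ factors, as in \cite{Che}. It is McDuff, and the subfactors $N_{\leq k}$ have spectral gap.

Bounded sequences $x_k\in N_{>k}$ are central. By convexity, an irreducible local bimodule has a nonzero $N_{>k}$-central vector for some $k$. So it has the form $X_0\otimes L^2N_{>k}$, and $X_0$ is trivial by Proposition \ref{prop:product} and \ref{f:triv}. Thus $\Chi(M)$ is trivial.

In the same way, a flip twist would have a nonzero $N_{>k}\otimes1$-central vector, contrary to Lemma \ref{lem:recognize}(1). So $M$ is not completely rational, and in particular it is not s-McDuff.
\end{ex}

\begin{quest}\label{q}
If $M\otimes M^{\op}$ is an elementary $\II_1$ factor, must $M$ be elementary?
\end{quest}

\section{Completely rational factors from real quadratic fields}\label{sec:examples}

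In this section we prove Theorem \ref{thm:D}. It shows that the finite index version of Question \ref{q} has a negative answer. We write $\ee(x)=e^{2\pi ix}$.

\subsection{Twisted crossed products}

Let a group $G\cong\bbR^m\times\bbZ^n$ act on a tracial von Neumann algebra $P$, preserving the trace. A continuous alternating bicharacter $\Omega$ on $G$ is the commutator of a 2-cocycle, which is unique up to coboundary \cite{Kle}. The twisted crossed product $P\rtimes_\Omega G$ is generated by $P$ and unitaries $u_g$ that implement the action and satisfy $u_gu_{g'}=\Omega(g,g')u_{g'}u_g$. It has a semifinite trace with $L^2(P\rtimes_\Omega G)=L^2P\otimes L^2G$. The following form of imprimitivity is standard.

\begin{lem}\label{lem:reduce}
Let $K\subseteq G$ be a closed subgroup that acts trivially on $P$, with $\Omega(K,K)=1$. Suppose the map $G\to\widehat K$ given by $\Omega$ is onto, with kernel $K^\perp$. Then $P\rtimes_\Omega G$ is stably isomorphic to $P\rtimes_\Omega(K^\perp/K)$.
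\end{lem}

\begin{proof}
Normalize $u$ to be a representation on $K$. In any twisted covariant pair, its spectral measure on $\widehat K=G/K^\perp$ commutes with $P$ and is a transitive system of imprimitivity. So induction identifies the twisted covariant pairs for $K^\perp/K$ with those for $G$, preserving commutants \cite{Mac,Tak}.

The regular pair for $G$ is the direct integral over $\psi\in\widehat K$ of the pairs induced from the pair $(L^2P,\psi)$ for $K$. These are all equivalent, since $G$ permutes the $\psi$ transitively. For $\psi=1$, induction in stages gives the pair induced from the regular pair for $K^\perp/K$. So the two regular pairs have stably isomorphic commutants. These commutants are the opposites of the two crossed products.
\end{proof}

\subsection{The construction}

Fix a prime $p\equiv1\pmod4$. Embed $\bbZ[\frac{1+\sqrt p}2]$ as a lattice $\Lambda\subseteq\bbR^2$ using the two real embeddings. Then $ab\in\bbZ$ for $(a,b)\in\Lambda$. The dual lattice $\Lambda^*$ for the form $(a,b)\cdot(a',b')=ab'+a'b$ is the image of $p^{-1/2}\bbZ[\frac{1+\sqrt p}2]$. So $[\Lambda^*:\Lambda]=p$. No nonzero vector of $\Lambda^*$ has a zero coordinate, and the second coordinates of $\Lambda$ are dense in $\bbR$. Put
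$$G=\{(s,t,b)\in\bbR^3:(s-t,b)\in\Lambda\}\cong\bbR\times\bbZ^2,\qquad\Omega(g,g')=\ee(b's-bt').$$
This bicharacter is alternating, because $b(s-t)\in\bbZ$. Given trace preserving flows $(P,\alpha)$ and $(Q,\beta)$, let $(s,t,b)$ act on $P\otimes Q$ by $\alpha_s\otimes\beta_t$, and define
$$[P,Q]^\pm=(P\otimes Q)\rtimes_{\Omega^{\pm1}}G.$$
The opposite algebra of $[P,Q]^+$ is $[P^{\op},Q^{\op}]^-$.

We use two flows and their opposites. The first is the flow $\beta$ on $R$, realized as the tracial Clifford algebra of $L^2(\bbR;\bbR)$, that is induced by translations. It has absolutely continuous spectrum on $L^2R\ominus\bbC$. The second is the flow $\beta*\id$ on $N=R*L\bbF_2$. It has absolutely continuous spectrum on $L^2N\ominus L^2(L\bbF_2)$. For any two of these flows, the diagonal flow on $P\otimes Q$ has no nonzero eigenvalue, and its fixed point algebra is a factor fixed by all of $G$.

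\begin{lem}\label{lem:factor}
For $P,Q\in\{N,R,N^{\op},R^{\op}\}$, the algebra $[P,Q]^\pm$ is a factor of type $\II$.
\end{lem}

\begin{proof}
The unitaries $u_{(r,r,0)}$ generate an algebra $C\cong L^\infty(\bbR)$, on which the trace is semifinite. Decompose the $L^2$ space according to the components of $G$. On the component with third coordinate $b$, $\Ad u_{(r,r,0)}$ acts as the diagonal flow times $\ee(\pm br)$. So there are no fixed vectors unless $b=0$.

If $x$ commutes with $C$, then $xh$ is a fixed vector for every square integrable $h\in C$. Hence the relative commutant of $C$ is the tensor product of $C$ with the fixed point factor. So the center lies in $C$. The unitaries $u_g$ act on $C$ by a dense group of translations, so the center is trivial. The factor is of type $\II$ because the trace is semifinite on the diffuse algebra $C$.
\end{proof}

\begin{prop}\label{prop:saddle}
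The factor $[N,R]^+\otimes[N^{\op},R^{\op}]^-$ is stably isomorphic to a factor $\cS$ that contains $[N,N^{\op}]^+\otimes[R,R^{\op}]^-$ with index $p$. These two tensor factors are each other's relative commutants in $\cS$.
\end{prop}

\begin{proof}
Let $\tilde G=G\times G\times\bbR^4$, with elements $(g_1,g_2,v,w,k,l)$. Let it act on $N,N^{\op},R,R^{\op}$ by the times $s_1+v$, $s_2+v$, $t_1+w$, $t_2+w$ respectively. Give it the bicharacter
$$\Omega(g_1,g_1')\,\overline{\Omega(g_2,g_2')}\;\ee(k'v-kv'+l'w-lw').$$
We apply Lemma \ref{lem:reduce} to two subgroups. For $K_1=\{(0,0,0,0,k,l)\}$ we have $K_1^\perp/K_1=G\times G$, and the crossed product is $[N,R]^+\otimes[N^{\op},R^{\op}]^-$.

The second subgroup is $K_2=\{(g',g',-s',-t',0,0):g'\in G\}$. It is isotropic and acts trivially. Write $g_1-g_2=(s,t,b)$ and $a'=s'-t'$. The pairing of a general element of $\tilde G$ with $K_2$ is
\begin{equation}\label{eq:pairing}
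\ee(b's-bt'+ks'+lt')=\ee\big((k+l-b)t'+(s,k)\cdot(a',b')\big).
\end{equation}
Every character of $K_2$ arises in this way, even with $b=0$ and $s=t$.

An element lies in $K_2^\perp$ exactly when $k+l=b$ and $\mu=(s,k)\in\Lambda^*$. Put $m=-l$ and $\nu=(t,m)$, so that $\mu-\nu=(s-t,b)$. Choosing representatives with $g_2=0$, we find
$$K_2^\perp/K_2=\{(v,w,\mu,\nu)\in\bbR^2\times\Lambda^*\times\Lambda^*:\mu-\nu\in\Lambda\},$$
with bicharacter
$$\ee\big(k'(s+v)-kv'\big)\;\ee\big(m(t'+w')-m'w\big)\;\ee(-\mu\cdot\nu').$$
Let $\cS$ be the corresponding crossed product.

The condition $\mu,\nu\in\Lambda$ defines an open subgroup of index $p$. Identify it with $G\times G$ using the coordinates $(s+v,v,k)$ and $(t+w,w,m)$. On this subgroup the three factors of the bicharacter are $\Omega$, $\Omega^{-1}$, and $1$. So its crossed product is $[N,N^{\op}]^+\otimes[R,R^{\op}]^-$, which has index $p$ in $\cS$.

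Suppose $x\in\cS$ commutes with $[R,R^{\op}]^-$. Let $h$ be a square integrable element of the abelian algebra generated by the unitaries $u_{(v,w,0,0)}$. Then $xh$ is fixed by $\Ad u_{(0,w,0,0)}$. On the component $(\mu,\nu)$, this group acts as the diagonal flow of $R\otimes R^{\op}$ times $\ee(-mw)$. So $xh$ is supported where $m=0$, that is, where $\nu=0$. Thus $x$ lies in the index $p$ subalgebra, and hence in $[N,N^{\op}]^+$ by Lemma \ref{lem:factor}. The other relative commutant is computed in the same way.
\end{proof}

\begin{prop}\label{prop:full}
The finite corners of $[N,N^{\op}]^+$ are full.
\end{prop}

\begin{proof}
A central sequence of a finite corner amplifies to a bounded sequence $(x_n)$ in $[N,N^{\op}]^+$ such that $\|x_n\zeta-\zeta x_n\|_2\to0$ for all vectors $\zeta$ in the $L^2$ space. It suffices to show that a subsequence differs from a sequence of scalars by a strongly null sequence.

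Let $L$ be the algebra generated by the $u_g$. Fix an injective positive square integrable $h\in C$, with $C$ as in Lemma \ref{lem:factor}. A bounded sequence $(y_n)$ tends to $0$ strongly if and only if $\|y_nh\|_2\to0$.

The conjugation representation of $\bbF_2$ on $L^2N\ominus\bbC$ has no almost invariant vectors. Indeed, $\bbF_2$ is not inner amenable, and $L^2N\ominus L^2(L\bbF_2)$ is a multiple of the coarse bimodule. The group $\bbF_2\times\bbF_2\subseteq N\otimes N^{\op}$ commutes with $L$, and the vectors $x_nh$ are almost invariant under it. Hence $x_n-E_L(x_n)\to0$ strongly, and likewise for the adjoints. So we may assume $x_n\in L$.

Let $\gamma$ be the dual action of $\widehat G$ on $L$. For $\kappa=(k,l)\in\bbR^2$, write $\gamma_\kappa$ for the action of the character $\ee(ks'+lt')$. Let $y\in R\otimes R^{\op}\subseteq N\otimes N^{\op}$ be the tensor product of two nonzero elements of trace zero. Its spectral measure $\mu_y$ for the action of $\bbR^2$ is absolutely continuous. On $L^2(N\otimes N^{\op})\otimes L^2L$, the unitary $u_g$ acts diagonally. Therefore
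$$\int_{\bbR^2}\|(\gamma_\kappa(x_n)-x_n)h\|_2^2\,d\mu_y(\kappa)=\|(x_ny-yx_n)h\|_2^2\to0.$$
Along a subsequence, $\gamma_\kappa(x_n)-x_n\to0$ strongly for $\mu_y$-almost every $\kappa$. The set of such $\kappa$ is a Borel subgroup of positive measure, so it is all of $\bbR^2$.

The same convergence holds for the characters $\ee(b'r)$, since they act by $\Ad u_{(r,r,0)}$. As noted after \eqref{eq:pairing}, these two families of characters generate $\widehat G$. So $\gamma_\psi(x_n)-x_n\to0$ strongly for all $\psi\in\widehat G$.

Average over the maximal compact subgroup of $\widehat G$. By dominated convergence, we may assume $x_n\in C=L^\infty(\bbR)$. Then $x_n(\cdot+r)-x_n\to0$ locally in $L^2$, for each $r\in\bbR$. By dominated convergence again, $\int_I\int_I|x_n(r)-x_n(r')|^2\,dr\,dr'\to0$ for every bounded interval $I$. So $(x_n)$ is asymptotically scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
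Let $M_0$ be a finite corner of $[N,R]^+$, and put $M=M_0\otimes R$. The factor $[R,R^{\op}]^-$ is amenable, since it is a twisted crossed product of an amenable algebra by an abelian group. By Lemma \ref{lem:factor} and Propositions \ref{prop:saddle} and \ref{prop:full}, $M_0\otimes M_0^{\op}$ contains a dual pair of $\II_1$ factors of index $p$. Tensoring the amenable member with $R\otimes R^{\op}$ gives such a pair in $M\otimes M^{\op}$.

By Theorem \ref{thm:B}, $M$ is completely rational and $\dim\Chi(M)=p$. A fusion category of prime Frobenius--Perron dimension is pointed \cite[Cor.~8.30]{ENO}. Invertible bimodules of finite order have von Neumann dimension $1$, so they come from automorphisms. Hence $\chi(M)\cong\bbZ/p$.

Suppose $M$ had an elementary subfactor of finite index. The Q-system in the proof of Proposition \ref{prop:dualpair} would then be an object of $\Chi(M)$ of dimension $\sqrt p$. This is impossible, since all dimensions in a pointed category are integers.
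\end{proof}

\end{document}
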